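\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ac}{\alpha_c}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Critical percolation in a three-dimensional loop soup]{Conformal Invariance and Universality of Critical Percolation in a Three-Dimensional Loop Soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We superpose a Brownian loop soup in $\RR^3$ and an independent Bernoulli percolation on $\ZZ^3$, and tune the latter so that the union is critical. For all intensities in an interval just below the percolation threshold of the soup, we prove that the critical clusters have a scaling limit, and that this limit is invariant under all M\"obius maps. The limit is universal: it is unchanged when Bernoulli percolation is replaced by any periodic Poisson process of convex grains from a fixed class.

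The limit is a non-trivial gluing of the soup. Cai and Ding recently constructed one such gluing, at intensity $1/2$, from the isomorphism with the Gaussian free field. We obtain a one-parameter family, from models with no known integrable structure.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{Brownian loop soup} of Lawler and Werner \cite{LW} organizes much of planar critical behavior. For $0<\alpha<\frac12$, the equation
\[
\alpha=\frac{(3\kappa-8)(6-\kappa)}{4\kappa}
\]
has two roots. The root in $(\frac83,4)$ describes the clusters of the soup of intensity $\alpha$ \cite{SW}. The root in $(4,6)$ lies in the range associated with critical FK clusters, and it arises from the first by a continuum form of critical percolation \cite{MSW}. There are thus two branches of conformally invariant models. They meet at the critical intensity of the soup, and the second one ends at Bernoulli percolation when $\alpha=0$.

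Much less is known in three dimensions. For critical Bernoulli percolation on $\ZZ^3$, absence of percolation and polynomial decay were proved only in 2026 (see \cite{WY,Fe} and their references), and the scaling limit is open. The scaling limit of loop-erased random walk \cite{Ko} rests on exact identities for harmonic functions.

The Brownian loop measure on $\RR^3$ is
\[
\mu=\int_{\RR^3}dx\int_0^\infty\frac{dt}{t}\,(2\pi t)^{-3/2}\,\PP_{x,x,t},
\]
where $\PP_{x,x,t}$ is the law of a Brownian bridge, viewed as an unrooted and unparametrized loop. The soup $\mathcal L_\alpha$ is the Poisson process of intensity $\alpha\mu$. In a family of sets, two members belong to the same \emph{cluster} if they are linked by a finite chain of members in which consecutive ones intersect. The family \emph{percolates} if some cluster is unbounded. Put
\[
\ac=\sup\{\alpha:\mathcal L_\alpha\text{ almost surely does not percolate}\}.
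\]
Then $\frac12\le\ac<\infty$, by \cite[Proposition 10.2]{CD} and \cite{JL}. The clusters of $\mathcal L_\alpha$, studied in \cite{JL,Ga}, form the first branch in three dimensions.

Settling a conjecture of Werner \cite{W2}, Cai and Ding \cite{CD} proved that the sign clusters of the Gaussian free field on the metric graph of $\ZZ^3$ have a conformally invariant scaling limit. It is a strict coarsening, or \emph{gluing}, of the clusters of $\mathcal L_{1/2}$. Their proof uses exact formulas that are special to intensity $\frac12$ and to metric graphs. They ask whether glued loop soups describe other critical models in three dimensions, and whether there is a picture like the planar one. We construct an interval of the second branch and prove that it attracts a large class of critical models.

\subsection{Main result}
A \emph{grain} is a compact convex set of diameter at most $2$ that contains a ball of radius $\frac1{100}$. A \emph{decoration} is a locally finite, $\ZZ^3$-invariant measure $\nu$ on grains such that the Poisson process of intensity $t\nu$ percolates for large $t$. Here are two examples.
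\begin{itemize}
\item \emph{Bernoulli bond percolation.} Let $\nu$ be the counting measure on the closed $\frac1{10}$-neighborhoods of the edges of $\ZZ^3$. The edge parameter is $1-e^{-t}$. The three directions may also be given different weights.
\item \emph{Boolean models.} Let $\nu$ be a translation invariant measure on balls or cubes.
\end{itemize}
Let $t_c=t_c(\alpha,\nu)$ be the supremum of the $t$ for which the Poisson process of intensity $\alpha\mu+t\nu$ almost surely does not percolate. We write $\omega_c$ for this process at $t=t_c$.

\begin{theorem}\label{main}
There is $\alpha_0<\ac$ such that for each $\alpha\in(\alpha_0,\ac)$ there is a random equivalence relation $\sim_\alpha$ on $\mathcal L_\alpha$, with bounded classes, that has the following properties.
\begin{itemize}
\item \textup{(Scaling limit and universality)} For every decoration $\nu$ we have $0<t_c<\infty$. For all $0<s<M$, the loops of $\delta\cdot\omega_c$ that have diameter at least $s$ and lie in $B(0,M)$, together with their partition into clusters of $\delta\cdot\omega_c$, converge in total variation as $\delta\downarrow0$ to the corresponding restriction of $(\mathcal L_\alpha,\sim_\alpha)$. The clusters of $\delta\cdot\omega_c$ converge in law to the unions of the classes of $\sim_\alpha$.
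\item \textup{(Conformal invariance)} The law of $(\mathcal L_\alpha,\sim_\alpha)$ is invariant under every M\"obius map.
\item \textup{(Non-triviality)} With positive probability, $\sim_\alpha$ relates loops that lie in different clusters of $\mathcal L_\alpha$.
\end{itemize}
\end{theorem}

Convergence of clusters means the following. For each $\eps>0$ there are couplings under which, with probability tending to one, a partial matching of the two families covers all sets of diameter at least $\eps$ that meet $B(0,1/\eps)$, and matched sets are within Hausdorff distance $\eps$.

The proof rests on the following estimate. It also separates these models from the one in \cite{CD}, whose two-arm exponent is $\frac52$.

\begin{theorem}\label{arms}
For every $\chi>0$ there are $\alpha_0<\ac$ and $C$ such that, for $\alpha\in(\alpha_0,\ac)$, every decoration and $1\le r<R$, the probability that two different clusters of $\omega_c$ cross $B(0,R)\setminus B(0,r)$ is at most $C(r/R)^{3-\chi}$.
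\end{theorem}

\subsection{Discussions}
\textbf{The rest of the branch.} We expect Theorem \ref{main} to hold for all $0<\alpha<\ac$. The branch should pass through the gluing of \cite{CD} at $\alpha=\frac12$ and tend to the scaling limit of Bernoulli percolation as $\alpha\downarrow0$. Our $\alpha_0$ is not explicit, and we do not reach these models or the FK-Ising model. Our loops are Brownian at all scales, and we do not treat random walk loops.

\textbf{Related ideas.} The picture of two fixed points that merge, with a marginal direction at the merger, comes from physics \cite{CNS}. Interpolating between microscopic models is the strategy of \cite{Ko,CD}, and a related approach to conformal invariance appears in \cite{BS}. In \cite{Ko,CD}, exact identities make each step of the interpolation harmless. Here we use two inequalities instead. Their proofs adapt Kesten's separation of arms \cite{Ke}, couplings of conditioned arms \cite{LV,GPS}, the comparison of derivatives of Aizenman and Grimmett \cite{AG}, and the sprinkling argument of Benjamini and Tassion \cite{BT}.

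\medskip
\textbf{Convention for constants.} The letters $c,C$ denote positive constants that may change from line to line. Numbered constants are fixed. Dependence on a parameter is either stated or shown by a subscript.

\section{Proof outline}

Let $\Pi(i,j)$ be $8^{j-i}$ times the probability that two different clusters cross an annulus with radii $2^i$ and $2^j$. A homogeneous perturbation at scale $2^i$ changes probabilities at scale $2^j$ at a rate of order $\Pi(i,j)$.

\textbf{Part I: Loss of memory.} Two arms conditioned to reach far regenerate at many scales. Hence any two perturbations at scale $2^i$ have proportional effects at scale $2^j$, up to a relative error $2^{-c_0(j-i)}$. Suppose that we exchange one decoration for another while holding a single probability at a very large scale fixed. Then all probabilities at scale $2^j$ move by $O(\Pi(0,j)2^{-c_0j})$.

\textbf{Part II: Near-marginality.} The exponent $c_0$ is small, so Part I is useful only if $\Pi$ grows very slowly. We prove that it does when $\alpha$ is near $\ac$. Otherwise, removing a few small loops would compensate for adding loops at many larger scales. This would produce a non-percolating model whose loops alone must percolate.

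\textbf{Part III: Conformal invariance.} A M\"obius map preserves the soup, and to first order it acts on a Boolean model by local dilations. By Parts I and II, local dilations are negligible at criticality.

\textbf{Organization of this paper.} Section \ref{s:pre} collects properties of the soup, and Section \ref{s:conn} proves a finite-size criterion. Sections \ref{s:two} and \ref{s:marg} carry out Parts I and II and prove Theorem \ref{arms}. The last three sections prove the three parts of Theorem \ref{main}.

\section{Preliminaries}\label{s:pre}

\subsection{Basic notions}
Write $B_r=B(0,r)$ and $\Lambda=2^{10}$. Capacity refers to the kernel $|x-y|^{-1}$. \emph{Band} $i$ consists of the loops with diameter in $(2^{i-1},2^i]$, and $\mu_i$ is the restriction of $\mu$ to it. A \emph{model} is a Poisson process $\omega$ of intensity
\[
\sum_{i\in\ZZ}a_i\mu_i+\nu,\qquad a_i\in[\ac/2,2\ac].
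\]
Here $\nu$ is a nonnegative multiple of a decoration that has been shrunk by a factor $\delta_0$. The large integer $1/\delta_0$ is fixed in Section \ref{s:two}, and no earlier constant depends on it.

Loops and grains are called \emph{objects}, and $\omega_{\le s}$ consists of the objects of diameter at most $s$. A \emph{path} is a concatenation of finitely many subpaths of loops and segments in grains. We use the Harris inequality and the Mecke and Russo formulas \cite{LP}. We also use the exploration property: once the objects connected to a given set are revealed, the other objects form the Poisson process restricted to those that avoid this set and the revealed objects.

\subsection{Properties of the loop measure}
We use three facts.

(L1) The measure $\mu$ is M\"obius invariant \cite{JL}. For $R\ge2r$, the loops that meet both $B_r$ and $\partial B_R$ have mass at most $Cr/R$.

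(L2) Let $A,A'\subset B_r$ be compact. The loops in $B_{4r}$ that meet both sets, and have diameter at least $r$ and capacity at least $c_1r$, have mass at least $c\capa(A)\capa(A')/r^2$. More generally, a loop or a Brownian path can be steered along a fixed tube of size $r$, and made to hit a set of capacity $\ge cr$ well inside it, at a bounded cost. This follows from the support theorem and the comparison of hitting probabilities with capacity.

(L3) The loops $\ell$ of diameter greater than $s$ that meet $B_{s/10}$ and satisfy $\capa(\ell\cap\bar B_{s/2})<s/K$ have mass at most $Ce^{-cK}$. Indeed, a Brownian crossing of $B_{s/2}\setminus B_{s/10}$ contains $cK$ independent pieces of radius $Cs/K$, and each has capacity at least $s/K$ with probability at least $\frac12$.

\subsection{Spatial Markov property}
Let $r<r'\le2r$ with $r'-r>4\delta_0$. An \emph{arc} is an excursion of a loop inside $B_{r'}$, with both endpoints on $\partial B_{r'}$, that meets $\bar B_r$. Let $\mathcal I(r,r')$ consist of the arcs and of the objects that meet $\bar B_r$ and lie in $B_{r'}$. The part of a loop between consecutive arcs is a \emph{connector}.

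Let $g_{y,z}$ be the measure on Brownian paths from $y$ to $z$ outside $\bar B_r$ whose mass is the Green function. Given $\mathcal I(r,r')$, with arcs $\gamma_1,\dots,\gamma_N$ running from $\gamma_k^-$ to $\gamma_k^+$, the successor permutation $\tau$ and the connectors have law proportional to
\begin{equation}\label{markov}
\prod_\ell a(\ell)\prod_k g_{\gamma_k^+,\gamma^-_{\tau(k)}}.
\end{equation}
Here $\ell$ runs over the resulting loops, and $a(\ell)=a_i$ on band $i$. The objects that avoid $\bar B_r$ are independent of all this. This follows from the excursion decomposition of $\mu$ and the Mecke formula, as in \cite{W1}.

Record the restriction of a loop to a set $U$ as the unordered family of its maximal subpaths in $U$. An event is \emph{determined in $U$} if it is a function of the restrictions of the objects. It is \emph{local in $U$} if, in addition, it ignores which subpaths belong to the same loop.

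\begin{lemma}\label{dec}
If $E$ is determined in $B_{4r}^c$, then $\PP(E\mid\mathcal I(r,r'))\le C(N,r'/r)\,\PP(E)$.
\end{lemma}
\begin{proof}
Take $r=1$. Given $\tau$, the connectors are independent up to a density bounded by $C^N$. The \emph{middle part} of a connector runs from its first to its last visit to $\partial B_3$. By the Harnack inequality, its sub-probability law is at most $C\mathbf m$, where $\mathbf m=\iint_{(\partial B_3)^2}g_{y,z}\,dy\,dz$.

The event $E$ depends on the objects avoiding $\bar B_1$, on $k\le N$ middle parts, and on their grouping into loops. Under $\PP$, again by Harnack, exactly $k$ middle parts with any prescribed grouping occur with measure at least $c(k,r')\mathbf m^{\otimes k}$. Sum over $k$ and over the groupings.
\end{proof}

Exchanging inside and outside gives the \emph{outward version} of each notion and statement above, with the same proof.

\begin{lemma}\label{ld}
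For each $\beta>0$ there is $\beta'>0$ such that the following holds. Let $r_k=\Lambda^kr$ with $r\ge\delta_0$. Let $E_k$ be local in $\{r_k/4\le|x|\le4r_k\}$, with $\PP(E_k)\le\beta'$. Then the probability that at least $n/4$ of $E_1,\dots,E_n$ occur is at most $\beta^n$.
\end{lemma}
\begin{proof}
Record the successive different spheres $\partial B_{2^ir}$ visited by a loop. Brownian motion steps outward with probability $\frac23$. So a closed itinerary with $m\ge2$ steps has $\mu$-mass at most $C(\sqrt2/3)^m$, and at most $2^m$ such itineraries start at a given sphere.

Let $N_k$ be the number of arcs in $\mathcal I(r_k/32,r_k/16)$. Since $2\sqrt2/3<1$, the exponential formula for Poisson processes gives $\EE e^{c\sum_{k\le n}N_k}\le C^n$. Hence $N_k>M$ holds for at least $n/8$ indices with probability at most $(Ce^{-cM/8})^n$.

The events $E_1,\dots,E_{k-1}$ are functions of $\mathcal I(r_k/32,r_k/16)$. By Lemma \ref{dec}, at least $n/8$ of the events $E_k\cap\{N_k\le M\}$ occur with probability at most $2^n(C_M\beta')^{n/8}$. Choose $M$ and then $\beta'$.
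\end{proof}

\section{Connecting probabilities}\label{s:conn}

\subsection{Thickness of clusters}
A curve in $\RR^3$ may be polar. We first show that large clusters are far from polar, in every model.

\begin{lemma}\label{thick}
Let $K$ be large and $m=\lfloor K^{1/3}\rfloor$. For every model, $x$ and $s$, the following holds with probability at least $1-e^{-m}$. Among the objects of $\omega_{\le s}$ contained in $B(x,3Ks)$, every cluster that meets $B(x,Ks)$ and $\partial B(x,2Ks)$ contains an object of capacity at least $s/K$.
\end{lemma}
\begin{proof}
An \emph{$s$-seed} is a compact subset of an object, of diameter at most $s$ and capacity at least $s/K$. Fix $\eps>0$. Let $\mathsf B(x,s)$ be the event that some cluster as above has no $s$-seed and contains a crossing chain of objects of diameter at least $\eps$. Chains are finite, so it suffices to prove $\PP(\mathsf B(x,s))\le e^{-m}$ for every $\eps$. This is trivial for $s<\eps$. Assume it at all scales up to $s/2$, and put $s_i=2^{-i}s$ for $m\le i\le m^2$.

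\textbf{Step 1: Seeds at many scales.} By (L3), the convexity of grains and a union bound, the following holds except with probability $e^{-m}/3$. For each $i$, every object in $B(x,3Ks)$ of diameter greater than $s_i$ has an $s_i$-seed within distance $2s_i$ of each of its points.

Put $w_i=C'(i/m)Ks_i$, with $C'$ a large constant. The events $\mathsf B(y,s_i)$, $y\in Ks_i\ZZ^3$, are finitely dependent. Counting lattice paths shows that, except with probability $2^{-10i}$, every curve in $B(x,2Ks)$ of diameter at least $w_i$ meets a ball $B(y,Ks_i)$ for which $\mathsf B(y,s_i)$ fails. These probabilities sum to less than $e^{-m}/3$.

Work outside these exceptional events. Near such a $y$, a crossing chain either uses an object larger than $s_i$, or crosses $B(y,2Ks_i)\setminus B(y,Ks_i)$ in $\omega_{\le s_i}$. In both cases its cluster has an $s_i$-seed near $y$. Cut the annulus around $x$ into shells of width $w_i$ and keep every third shell. We find that the cluster contains $n_i\asymp2^im/i$ many $s_i$-seeds, whose distances from $x$ differ by at least $Ks_i$.

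\textbf{Step 2: The capacities add up.} On each $s_i$-seed put a measure of mass $s_i/K$ and potential at most $1$. Let $\rho_i$ be their sum and $\rho=\sum_i\rho_i$. The masses satisfy $|\rho_i|\asymp(m/i)s/K$, so $|\rho|\ge c(m\log m)s/K$.

The potential of $\rho_i$ is at most $1+C/K$ within distance $s_i$ of the $s_i$-seeds, and at most $C/K$ elsewhere. For $i'\ge i$, the first region has $\rho_{i'}$-mass at most $|\rho_i|(2^{i-i'}+C/K)$. Hence the energy of $\rho$ is at most $C|\rho|(1+m^2/K)\le C|\rho|$. The union of the seeds therefore has capacity at least $c(m\log m)s/K$.

\textbf{Step 3: A new seed.} Let $\mathcal N$ be the set of loops of capacity at least $s/K$ and diameter at most $8s/(c_1K)$. Each of them is an $s$-seed. So a cluster witnessing $\mathsf B(x,s)$ is also a cluster after $\mathcal N$ is removed, and it is missed by the independent process $\omega\cap\mathcal N$.

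By (L2) and subadditivity of capacity, a cluster with the seeds of Step 1 is missed with probability at most $e^{-cm\log m}$. Such clusters contain disjoint objects of diameter at least $s_m/K$, so their expected number is at most $C(K^22^m)^3$. The product is less than $e^{-m}/3$.
\end{proof}

Call $z$ \emph{$s$-thick} if the event in Lemma \ref{thick} holds at each point of a fixed $Ks$-net of $\partial B(z,10Ks)$. This depends on the objects of $\omega_{\le s}$ in $B(z,13Ks)\setminus B(z,7Ks)$, and fails with probability at most $Ce^{-K^{1/3}}$. If $z$ is $s$-thick, every crossing of that annulus in $\omega_{\le s}$ is connected inside it to an object of capacity at least $s/K$. By (L2), two such crossings are joined by a set of loops with diameters in $[Ks,200Ks]$ whose mass is at least $cK^{-4}$.

\subsection{A finite-size criterion}
We aim for the bound
\begin{equation}\label{expo}
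\PP\big(B(x,s)\leftrightarrow\partial B(x,ks)\text{ in }\omega_{\le s}\big)\le Ce^{-ck}\qquad(x\in\RR^3,\ k\ge1).
\end{equation}
By the usual Peierls argument, for each $M\ge3$ there is $p_M>0$ with the following property. If for some $r\ge s$ all annuli $B(x,Mr)\setminus B(x,r)$ are crossed by $\omega_{\le s}$ with probability at most $p_M$, then \eqref{expo} holds with constants depending on $M$ and $r/s$.

\begin{proposition}\label{crit}
There is $K_1$ such that \eqref{expo} holds, with universal constants, whenever $\omega_{\le K_1s}$ almost surely does not percolate.
\end{proposition}
\begin{proof}
Rescale so that $s=1$. The law of $\omega_{\le1}$ is then invariant under a cubic lattice of mesh at most $50$. Take $M$ large, and then $r$ large. Suppose that some annulus with radii $r$ and $Mr$ is crossed by $\omega_{\le1}$ with probability greater than $p_M$. It suffices to show that $\omega_{\le200r}$ percolates.

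\textbf{Step 1: Amplification.} Let $q(s)$ be the crossing probability for $\omega_{\le s}$. We claim that, for a fixed integer $m$ and $1\le s\le\sqrt r$,
\begin{equation}\label{amp}
1-q(sr^{1/(2m)})\le(1-q(s))^2+o(1)\qquad(r\to\infty).
\end{equation}
Let $X$ be the inner ball together with its clusters in $\omega_{\le s}$. Define $Y$ likewise for the exterior of the outer ball. Given $X$ and the absence of a crossing, the objects avoiding $X$ can be taken from an independent copy. Follow a crossing of that copy from outside until its first object that meets $X$. This shows that $\operatorname{dist}(X,Y)\le s$ with conditional probability at least $q(s)$. In that case choose $z\in\ZZ^3$ within $2s$ of both sets.

Consider the scales $s_k=s(200K)^k$ with $0\le k<n=\lfloor\log r/(2m\log(200K))\rfloor$. Thickness of a given point at these scales is a sequence of independent events. If $K=K(m)$ is large, a union bound shows that with probability $1-o(1)$ every lattice point near the annulus is thick at half of them.

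Reveal the objects in increasing order of diameter. At each scale where $z$ is thick, a loop with diameter in $(s_k,s_{k+1}]$ joins $X$ to $Y$ with conditional probability at least $cK^{-4}$. This remains true if the inner ball or the exterior comes within $13Ks_k$ of $z$, since it then has large capacity there. This proves \eqref{amp}.

Iterating $m$ times, with $m$ large, gives $q(\sqrt r)\ge1-M^{-4}$. By periodicity, each ball $B(z,2r)$ is joined to $\partial B(z,Mr/2)$ in $\omega_{\le\sqrt r}$ with probability at least $1-M^{-4}$.

\textbf{Step 2: Merging.} We follow \cite{BT}. Put $K=M^{1/10}$ and $s=r/K$. Call a cluster of the objects of $\omega_{\le s}$ in $B_{Mr}$ \emph{long} if it meets $B_{Mr/8}$ and $\partial B_{Mr/4}$. With probability tending to one as $M\to\infty$, each $z\in r\ZZ^3\cap B_{Mr/7}$ is $s$-thick and has the connection just described. Moreover there are at most $M^4$ long clusters, because each contains an object of capacity at least $r/K^2$.

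Split the loops with diameter in $[r,200r]$ into $n=\lceil10\log M\rceil$ independent batches. Take equally spaced radii $Mr/8=\rho_0>\dots>\rho_n=Mr/16$. After $k$ batches, consider the classes of long clusters that are connected to each other. Let $N_k$ count the classes containing a long cluster that meets $B_{\rho_k}$.

Suppose that at least two classes meet $B_{\rho_{k+1}}$, and let $X$ be one of them. The grid points near any sphere between $\rho_{k+1}$ and $\rho_k$ form a connected set, and each is within $2r$ of a long cluster. So one of them is within $7r$ both of $X$ and of another class. This gives $cM/n$ well separated places to merge. The next batch fails to merge $X$ with another class counted by $N_k$ with probability at most $\exp(-cMK^{-4}n^{-2})$.

Thus $N_{k+1}\le\max(1,N_k/2)$ for all $k$, and hence $N_n=1$, with probability tending to one. The translates of the resulting event by $\frac{Mr}{100}\ZZ^3$ are finitely dependent, and neighboring ones share a long cluster. So $\omega_{\le200r}$ percolates.
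\end{proof}

\subsection{Tame models}
Put $\eps_0=p_{30}/2$ and let $K_0$ be large. For $R\ge1$, let $G_R$ be the probability that some cluster of $\omega_{\le R}$ contains two objects of diameter at least $R/K_0^2$ that lie in $B_{50K_0R}$ and are at distance at least $K_0R$. We will have $2\delta_0<K_0^{-2}$, so these objects are loops. A model is \emph{$R$-tame} if $G_R\le\eps_0$.

\begin{lemma}\label{tame}
The following hold if $K_0$ is large enough.
\begin{enumerate}
\item An $R$-tame model satisfies \eqref{expo} for all $s\le R$, and $G_{R'}\le\eps_0/2$ for $R'\le R/K_1$.
\item A non-percolating model has $G_R\le\eps_0/2$ for all $R$. Conversely, a model that is $R$-tame for arbitrarily large $R$ does not percolate. For such models, $\PP(B_r\leftrightarrow\partial B_{kr})\to0$ as $k\to\infty$, uniformly in $r\ge1$.
\item For $v>0$ there is $T(v)$ such that no $2^b$-tame model has $a_i\ge\ac+v$ on $T(v)$ consecutive bands in $[0,b]$.
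\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{thick} along the spheres of radii $10K_0R$ and $20K_0R$. It shows that $\omega_{\le R}$ crosses an annulus with radii $K_0R$ and $30K_0R$ with probability at most $G_R+Ce^{-K_0^{1/3}}$. This is strictly less than $p_{30}$ in an $R$-tame model, which gives \eqref{expo} for $R/K_1\le s\le R$. For smaller $s$ use Proposition \ref{crit}. Its conclusion also gives $G_s\le CK_0^3e^{-cK_0}\le\eps_0/2$. This proves (1) and the first claim of (2).

Suppose that \eqref{expo} holds for all $s$. With probability at least $c$, a given dyadic annulus meets no large object and is not crossed by the small ones. By (L1), these events are asymptotically independent for widely separated annuli. This proves (2).

Finally, $\mathcal L_{\ac+v}$ has $G_1>\eps_0$, by (2) and scale invariance. Chains are finite, so finitely many bands already achieve this. Now (3) follows from (1).
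\end{proof}

The probability $G_R$ is increasing and lower semicontinuous in the intensities. So by (2), neither $\mathcal L_{\ac}$ nor $\omega_c$ percolates.

\section{Two-arm probabilities}\label{s:two}

In this section the model is $R_*$-tame, and all radii lie in $[\Lambda^{-2},\Lambda^2R_*]$. We apply \eqref{expo} only to objects much smaller than these radii. All estimates are uniform in the model and in the center.

A \emph{cluster in $U$} is a class of objects for the relation generated by intersecting at a point of $U$. Let $\mathsf A(r,R)$ be the event that two different clusters in $\bar B_R\setminus B_r$ each contain a path crossing this annulus. It is the sure event if $R\le r$. It is determined in the annulus, and it implies the same event for any smaller concentric annulus. Put $\pi(r,R)=\PP(\mathsf A(r,R))$.

\subsection{Good radii}
We use parameters $\eta,N_0,\theta,\theta',\eps$, chosen in this order. Let $\mathcal I_r=\mathcal I(r,(1+\eta)r)$. The two \emph{ends} of an arc are its parts before the first, and after the last, visit to $\bar B_r$. An object is \emph{small} if its diameter is at most $\eps r$.

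The \emph{data} $\mathcal D_r$ consist of $\mathcal I_r$ and of the other small objects in $B_{2r}$ that are connected to $\mathcal I_r$ through such objects. In clusters of the data, each arc counts as a separate object. The radius $r$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(a)] Every path crossing $\bar B_r\setminus B_{r/2}$ can be continued, inside $\mathcal I_r$ and outside $B_{r/4}$, to an endpoint of an arc.
\item[(b)] There are at most $N_0$ arcs. Each endpoint is at distance at least $\theta r$ from all of $\mathcal I_r$ except its own end.
\item[(c)] All clusters of $\mathcal D_r\setminus\mathcal I_r$ have diameter less than $\theta'r$.
\end{enumerate}
This event is local in $\{r/4\le|x|\le4r\}$.

\begin{lemma}\label{good}
Given $\beta'>0$, there are $\eta,N_0,\theta$ such that $\PP(r\text{ is not good})\le\beta'$ for every $\theta'>0$, provided that $\eps$ and then $\delta_0$ are small enough.
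\end{lemma}
\begin{proof}
For fixed $\eta$, condition (b) concerns finitely many loops, and these are dominated by $\mathcal L_{2\ac}$. Almost surely it holds for some $N_0$ and $\theta$. Condition (c) follows from \eqref{expo}. It remains to treat (a).

We first record a consequence of \eqref{expo}. With high probability, every path crossing $B(z,2s)\setminus B(z,s)$ meets a loop of diameter comparable to $s$. Brownian subpaths have positive capacity. So if $\vartheta$ is small, then with probability as close to one as we wish, every such path meets a loop subpath in $B(z,3s)\setminus B(z,s/2)$ of capacity at least $\vartheta s$. Call $(z,s)$ \emph{rich} in this case.

By Lemma \ref{ld} and a union bound, the following has probability tending to one as $\eta_1\to0$. Each point of an $\eta_1r$-net of $\partial B_r$ is rich at half of the scales $s=\Lambda^k\eta_1r\le r/\Lambda$, $k\ge1$.

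Consider the path components in $B_r\setminus B_{r/4}$ that cross $B_r\setminus B_{r/2}$. Call one \emph{anchored} if it meets a loop of diameter at least $\vartheta\eta_1r$ that goes on from there to $\partial B_r$ without entering $B_{r/4}$. Call a loop \emph{fresh} if it meets $\partial B_r$ and its diameter is in $[\eta_1r,r/10]$.

An unanchored component remains a component when the fresh loops are removed. Take a net point $z$ near a point where it reaches $\partial B_r$. At every rich scale, it contains a set of capacity at least $\vartheta s$ in $B(z,3s)$, since otherwise the subpath above would reach $\partial B_r$ and anchor it. By (L2), the independent fresh loops miss a component with this property with probability at most $\eta_1^{c\vartheta}$.

The number of crossing components is tight, uniformly in $\eta_1$. Indeed, by \eqref{expo} they contain disjoint loop subpaths of diameter comparable to $r$. Hence all of them are anchored with high probability if $\eta_1$ is small.

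Finally, only finitely many excursions outside $B_{r/4}$ of loops of diameter at least $\vartheta\eta_1r$ reach $\partial B_r$. Almost surely each of them leaves $\bar B_r$. So they all reach $\partial B_{(1+\eta)r}$ with high probability if $\eta$ is small. This gives (a).
\end{proof}

\subsection{Gluing}
Let $\Gamma_\pm=\{\pm x_1\ge|x|/2\}$. A configuration is \emph{clean at $r$} if the following hold.
\begin{itemize}
\item Exactly two objects that are not small meet $B_{8r}$. They are loops $\ell_\pm$ in $\Gamma_\pm\cap(B_{20r}\setminus B_{3r})$ that meet $\partial B_{10r}$ and have $\capa(\ell_\pm\cap\bar B_{4r})\ge c_1r$.
\item Every chain of small objects, each meeting $B_{8r}$, has diameter less than $\theta'r$.
\end{itemize}

Given $\mathcal D_r$, we obtain the remaining objects from an independent copy $\tilde\omega$ of $\omega$. We delete from it the objects that meet $\bar B_r$, and the small objects in $B_{2r}$ that meet the data.

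\begin{lemma}\label{glue}
Let $\theta'$ be small, depending on $\eta,N_0,\theta$. Condition on good data $\mathcal D_r$ with two different marked arcs $\gamma_\pm$, and on $\tilde\omega$, which we assume clean at $r$. With probability at least $c_*>0$, all of the following hold.
\begin{itemize}
\item Each arc closes into its own loop inside $B_{5r}$.
\item The objects not contained in $B_{6r}$ are the same in $\omega$ and $\tilde\omega$.
\item The connections among these objects and $\mathcal I_r$ are exactly those generated by the data, by $\tilde\omega$, and by two links from $\gamma_\pm$ to $\ell_\pm$.
\end{itemize}
\end{lemma}
\begin{proof}
From each endpoint draw a radial segment to $\partial B_{2r}$. Join the two segments of each arc by a curve in $B_{5r/2}\setminus B_{2r}$, keeping these curves disjoint. Let the curve of $\gamma_\pm$ make a detour through a neighborhood of $\Gamma_\pm\cap(\bar B_{4r}\setminus B_{3r})$.

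By (b) and compactness, the curves have tubular neighborhoods with the following property. Each is at distance at least $3\theta'r$ from the other tubes, from $\bar B_r$, and from $\mathcal I_r$ apart from its own two ends. It is also at this distance from the sets $\Gamma_\pm\setminus B_{3r}$, apart from its own one.

By (b), all Green functions in \eqref{markov} are comparable. So by (L2), with probability at least $c_*$ the permutation is the identity, each connector stays in its tube, and the connector of $\gamma_\pm$ hits $\ell_\pm$. By (c) and cleanliness, chains of small objects are too short to create any other connection.
\end{proof}

Goodness, cleanliness and Lemmas \ref{good} and \ref{glue} all have outward versions, in which the radius $\lambda r$ is replaced by $r/\lambda$. For $R\ge\Lambda r$ we define two events.
\begin{itemize}
\item $\mathsf U(r,R)$: the configuration is clean at $r$, the loops $\ell_\pm$ lie in different clusters in $\bar B_R$, and each is joined to $\partial B_R$.
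\item $\mathsf C(r,R)$: the configuration is clean at $r$ and outward clean at $R$, with loops $\ell_\pm$ and $\ell'_\pm$. The loop $\ell_\pm$ is connected to $\ell'_\pm$, and $\ell_+$ is not connected to $\ell_-$.
\end{itemize}
Note that $\mathsf U(r,R)\subset\mathsf A(4r,R)$. We claim that
\begin{equation}\label{corr}
\min\{\PP(\mathsf U(r,R)),\PP(\mathsf C(r,R))\}\ge c(r/R)^{C_0},
\end{equation}
where $C_0$ does not depend on the parameters. To see this, place a chain of $O(\log(R/r))$ loops in each cone, using (L2). In each dyadic shell of radius $\rho$, forbid all other objects larger than $\eps_1\rho$, and all clusters of $\omega_{\le\eps_1\rho}$ of diameter $\rho/100$. Here $\eps_1$ is a small universal constant. By \eqref{expo} and the Harris inequality, this costs a universal constant per shell. The stronger requirements at the two ends affect only $c$.

We now fix $\beta=\Lambda^{-4C_0-4}$, then $\beta'$ from Lemma \ref{ld}, then the parameters, and finally $\delta_0$.

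\subsection{Quasi-multiplicativity}

\begin{proposition}\label{qm}
The following hold.
\begin{enumerate}
\item For $r\le\rho\le R$ we have $\pi(r,R)\asymp\pi(r,\rho)\pi(\rho,R)$ and $\pi(r,R)\ge c(r/R)^{C_0}$.
\item For $R\ge\Lambda r$, both $\mathsf U(r,R)$ and $\mathsf C(r,R)$ have probability at least $c\pi(r,R)$.
\item If $s\le r\le\rho\le R$ and $E$ is determined in $\bar B_\rho\setminus B_r$, then
\[
\PP\big(\mathsf A(s,r)\cap E\cap\mathsf A(\rho,R)\big)\le C\pi(s,r)\,\PP(E)^{1/2}\,\pi(\rho,R).
\]
The case $\rho=R=\infty$, without the last factor, is allowed.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\rho_k=\Lambda^{-k}\rho$, $1\le k\le n$, be the radii of this form that are at least $\Lambda r$. Let $q_k$ be the probability that $\rho_k$ is good and that its data contain two arcs in different clusters in $B_r^c$, each with a path from an endpoint to $\partial B_r$. Put $q_{n+1}=1$.

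By (a), this event occurs whenever $\mathsf A(r,\rho)$ occurs and $\rho_k$ is good. Split according to the least $k$ for which $\rho_k$ is good. Lemmas \ref{dec} and \ref{ld} give
\begin{equation}\label{sep}
\pi(r,\rho)\le C\sum_k\beta^kq_k.
\end{equation}
In the same way, $\pi(\rho,R)\le C\sum_k\beta^kq'_k$, where $q_k'$ is the outward analogue at radius $\Lambda^k\rho$.

Apply the outward version of Lemma \ref{glue} with $\tilde\omega\in\mathsf C(r,\Lambda^k\rho)$, and use \eqref{corr}. This gives $\PP(\mathsf U(r,R))\ge c(r/(\Lambda^k\rho))^{C_0}q_k'$. For the last index, this bound is \eqref{corr} itself. Summing over $k$, we get
\begin{equation}\label{ext}
\PP(\mathsf U(r,R))\ge c(r/\rho)^{C_0}\pi(\rho,R).
\end{equation}
Next apply Lemma \ref{glue} at $\rho_k$ with $\tilde\omega\in\mathsf U(\rho_k,R)$. By \eqref{ext},
\begin{equation}\label{qk}
\pi(r,R)\ge c\Lambda^{-C_0k}q_k\,\pi(\rho,R).
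\end{equation}
For $k=n+1$ this follows directly from \eqref{ext}. Together with \eqref{sep} and \eqref{corr}, this proves both lower bounds in (1).

The bound for $\mathsf U$ in (2) is \eqref{ext} with $\rho=r$. For $\mathsf C$, repeat the decomposition \eqref{sep} for the event $\mathsf U(r,R)$. Now $q_k$ also requires cleanliness at $r$ and that the two arcs be connected to $\ell_\pm$. Then glue with $\tilde\omega\in\mathsf C(\rho_k,R)$.

For (3), split according to the first good radius $\Lambda^{-k}r$ and the first outward good radius $\Lambda^l\rho$. Apply Lemma \ref{dec}, then its outward version, and then H\"older's inequality with exponents $2,4,4$. The probability is at most
\[
C\sum_{k,l}q_kq'_l\,\PP(E)^{1/2}\beta^{(k+l)/4},
\]
where $q_k$ now refers to the pair $(s,r)$. By \eqref{qk} and its outward version, $q_k\le C\Lambda^{C_0k}\pi(s,r)$ and $q_l'\le C\Lambda^{C_0l}\pi(\rho,R)$. The sum converges by the choice of $\beta$. This proves (3), and with it the upper bound in (1).
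\end{proof}

In particular, changing either radius by a bounded factor changes $\pi$ by a bounded factor. We use this without comment.

\subsection{Loss of memory}
A bounded function $f(\omega)$ is \emph{outer at $R$} if it depends only on the objects not contained in $B_R$ and on their partition into clusters in $\bar B_R$. For an object $\zeta\subset B_s$ with $s\le R$, put
\[
D_\zeta f=\EE[f(\omega\cup\{\zeta\})-f(\omega)].
\]
The increment vanishes unless $\zeta$ meets two different clusters in $\bar B_R$ that reach $\partial B_R$. Call this event $\mathsf L$. It implies $\mathsf A(s,R)$.

Let $\|f\|$ be the infimum of $M\PP(\mathsf D)$ over $M$ and $\mathsf D$ such that all these increments are bounded by $M\mathbf 1_{\mathsf D}$, where the event $\mathsf D$ depends only on objects avoiding $\bar B_R$. Then
\begin{equation}\label{triv}
|D_\zeta f|\le\pi(s,R)\|f\|.
\end{equation}

\begin{proposition}\label{det}
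There is $c_0\in(0,1)$ with the following property. Let $\zeta\subset B_s$ and $\zeta'\subset B_{s'}$. Let $f,f'$ be outer at $R,R'$, and assume $r:=s\vee s'\le\rho:=R\wedge R'$. Then
\[
|D_\zeta f\,D_{\zeta'}f'-D_\zeta f'\,D_{\zeta'}f|\le C(r/\rho)^{c_0}\pi(s,R)\pi(s',R')\|f\|\|f'\|.
\]
\end{proposition}
\begin{proof}
Use independent copies $\omega$ and $\omega'$ for $\zeta$ and $\zeta'$. Let $r_k=\Lambda^kr$, $1\le k\le n$, be the radii of this form that are at most $\rho/\Lambda$.

Say that $\omega$ is \emph{ready} at $k$ if $r_k$ is good and two different clusters of the data both meet $\zeta$ and contain an arc. In that case mark two such arcs. Say that $\omega$ \emph{regenerates} at $k$ if it is ready, $\tilde\omega$ is clean, and the event of Lemma \ref{glue} occurs. We thin the last event by an independent coin, so that its conditional probability is exactly $c_*$.

Let $\mathcal G_k$ be generated by the data of both copies at $r_k$ and by the auxiliary randomness used before step $k$. Regeneration at $k$ is $\mathcal G_{k+1}$-measurable.

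Given $\mathcal G_k$ and regeneration at $k$, the law of $\tilde\omega$ is $\PP(\cdot\mid\text{clean at }r_k)$. For an outer function, adding $\zeta$ then has the same effect as joining $\ell_+$ to $\ell_-$ in $\tilde\omega$. So the mean increment is a number $\Delta_kf$ that depends neither on $\zeta$ nor on $\mathcal G_k$.

Let $p_k$ be the probability that $k$ is the first step at which both copies regenerate. This event contributes $p_k\,\Delta_kf\,\Delta_kf'$ to each of the two products, and these contributions cancel.

By Proposition \ref{qm}(1), $\pi(s,R')\pi(s',R)\asymp\pi(s,R)\pi(s',R')$. The events $\mathsf D$ are independent of $\mathsf L,\mathsf L'$ and of all regenerations. It therefore suffices to prove
\begin{equation}\label{noreg}
\PP(\mathsf L\cap\mathsf L',\ \text{no common regeneration})\le Ce^{-cn}\pi(s,R)\pi(s',R').
\end{equation}

By Lemma \ref{ld} and Proposition \ref{qm}, the probability that $\mathsf L$ occurs and at least $n/4$ of the radii are not good is at most $C\beta^{n/2}\Lambda^{C_0n}\pi(s,R)$. The same holds for the second copy. On the rest of $\mathsf L\cap\mathsf L'$, both copies are good at $n/2$ or more steps. By (a), they are ready at these steps.

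If $\omega$ is ready at $k$, then Proposition \ref{qm}(2) and Lemma \ref{dec} give
\[
\PP(\mathsf L,\ \text{regeneration at }k\mid\mathcal G_k)\ge c_*\PP(\mathsf U(r_k,R))\ge c\pi(4r_k,R)\ge c\,\PP(\mathsf L\mid\mathcal G_k).
\]
Now condition on $\mathsf L\cap\mathsf L'$. Each step at which both copies are ready is a common regeneration with probability at least $c$, given $\mathcal G_k$. This proves \eqref{noreg}.
\end{proof}

\section{Near-marginality}\label{s:marg}

From now on we write $G_j$ for $G_{2^j}$ when $j$ is a band index, and we put
\[
\Pi(i,j)=8^{j-i}\pi(2^i,2^j).
\]
In a $2^b$-tame model, Proposition \ref{qm} gives
\begin{equation}\label{Pi}
\Pi(i,k)\asymp\Pi(i,j)\Pi(j,k),\qquad C^{-(j-i+1)}\le\Pi(i,j)\le8^{j-i}
\end{equation}
for $0\le i\le j\le k\le b$.

\subsection{Linear response}
An \emph{observable at scale $2^j$} is an expectation $F=\EE f$ with $|f|\le1$, of the following kind. For some $L\ge1$ and $S\le2^jL$, the function $f$ depends on the loops in $B_{2^jL}$ with diameter in $[2^j/L,S]$, and on their partition into clusters of $\omega_{\le S}$. We use it only in $2^b$-tame models with $2^j\vee S\le2^b$. Constants may depend on $L$.

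One example is $G_j$. Another is $H_j=H_j^{(T)}$, where $T\ge10$. It is the probability that two different clusters of $\omega_{\le2^{j+T}}$ each contain two loops of diameter at least $2^j$, one in $B_{20\cdot2^j}$ and one in $B_{2^{j+T}}\setminus B_{2^{j+T}/20}$.

A \emph{direction of scale $i$} is either $\mu_i$ with $i\ge0$, or a periodic measure on shrunken grains, in which case $i=0$. In the second case constants may depend on its mass per unit volume. We write $\partial_\sigma F$ for the derivative in direction $\sigma$, and $\partial_i=\partial_{\mu_i}$.

The criterion behind \eqref{expo} is an open condition. So near a tame model, $F$ is continuously differentiable and Russo's formula $\partial_\sigma F=\int D_\zeta f\,\sigma(d\zeta)$ holds.

\begin{lemma}\label{lin}
In a $2^b$-tame model, let $\sigma,\sigma'$ have scales $i,i'$, and let $F,F'$ have scales $2^j,2^{j'}$. Assume $g:=j\wedge j'-i\vee i'\ge0$. Then
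\begin{gather}
|\partial_\sigma F|\le C\Pi(i,j),\qquad\partial_iG_j\asymp\Pi(i,j),\qquad8^TH_j\asymp\Pi(j,j+T),\label{size}\\
|\partial_\sigma F\,\partial_{\sigma'}F'-\partial_\sigma F'\,\partial_{\sigma'}F|\le C2^{-c_0g}\,\Pi(i,j)\Pi(i',j').\label{det2}
\end{gather}
The constants in the last two relations of \eqref{size} are universal.
\end{lemma}
\begin{proof}
For $x\in\ZZ^3$ and $\rho=2^j/(3L)$, let $\mathsf N$ be the event that no object larger than $S$ meets $\bar B(x,\rho)$. It is independent of $f$, and $\PP(\mathsf N)\ge c$. The function $f_x=f\mathbf 1_{\mathsf N}/\PP(\mathsf N)$ is outer at $\rho$ around $x$, and it has the same mean increments as $f$. By \eqref{expo}, $\|f_x\|\le Ce^{-c|x|/2^j}$.

Assign each object to the unit cube that contains its circumcenter. Each cube then has $\sigma$-mass at most $C8^{-i}$. Translate $x$ to the origin, and sum \eqref{triv} over $x$ and Proposition \ref{det} over pairs $x,x'$. This gives the first bound and \eqref{det2}. If $j-i$ is bounded, the first bound follows directly from \eqref{expo}. If $g$ is bounded, \eqref{det2} follows from the first bound.

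The event $\mathsf C(2^j,2^{j+T})$ implies the event defining $H_j$. Conversely, suppose that the latter occurs and that no loop larger than $2^{j+T}$ meets $\bar B_{2^{j+T}}$. Then $\mathsf A(20\cdot2^j,2^{j+T}/20)$ occurs. This proves the third relation.

It remains to bound $\partial_iG_j$ below. Let $R=2^j$ and $x\in10\cdot2^i\ZZ^3\cap B_R$, and start from $\mathsf C(2^i/\Lambda,R)$ centered at $x$. In $B_{60K_0R}\setminus B(x,0.9R)$, forbid objects larger than $cR$ and clusters of smaller objects of diameter $R/100$. Given the objects that meet $B(x,0.6R)$, these requirements and $\mathsf C$ are decreasing. So by the Harris inequality and \eqref{expo} they cost a constant factor.

At a further constant cost, prolong $\ell'_\pm$ along the axes of the cones, to distance $0.6K_0R$, by chains of loops of diameter about $R/2$. The event defining $G_j$ now fails. It holds as soon as we add a loop of band $i$ that meets both $\ell_+$ and $\ell_-$, and such loops have mass at least $c$. Sum over $x$.
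\end{proof}

\begin{lemma}\label{key}
In a $2^b$-tame model, consider a velocity $\sum_\sigma v_\sigma\sigma$ with $\sum_\sigma v_\sigma\partial_\sigma G_b=0$. Let $i(\sigma)\le b$ be the scale of $\sigma$. Then an observable at scale $2^j$ changes at a rate
\begin{equation}\label{star}
|\dot F|\le C\sum_{i(\sigma)\le j}|v_\sigma|\,\Pi(i(\sigma),j)\,2^{-c_0(j-i(\sigma))}+C\sum_{i(\sigma)>j}\frac{|v_\sigma|}{\Pi(j,i(\sigma))}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\lambda=\partial_0F/\partial_0G_b$, so that $|\lambda|\le C/\Pi(j,b)$. Then $\dot F=\sum_\sigma v_\sigma(\partial_\sigma F-\lambda\partial_\sigma G_b)$. For $i(\sigma)\le j$, use \eqref{det2} with $\sigma'=\mu_0$ and $F'=G_b$. For $i>j$ we have $|\lambda\partial_iG_b|\le C/\Pi(j,i)$, while $\partial_iF$ is bounded and vanishes unless $i\le j+C$.
\end{proof}

\subsection{Trading small loops for large ones}
Fix $T$, and let $j_k=j_0+kT$ for $0\le k\le n$, with $0\le j_0$ and $j_n\le b$. \emph{Block} $k$ consists of the bands in $(j_{k-1},j_k]$. Put $P_k=\Pi(j_{k-1},j_k)$.

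\begin{lemma}\label{trade}
There are a universal $C_1$ and constants $A_T\ge1$, $e_T>0$ with the following property. Take a $2^b$-tame model with $a_i\in[\frac34\ac,\frac54\ac]$ for $i\ge0$. Given $v_1,\dots,v_n\ge0$, define
\[
d_n=0,\qquad d_{k-1}=C_1d_k/P_k+A_Tv_k.
\]
Assume that $d_k\le e_T$ for all $k$. Then the model remains $2^b$-tame if we add $v_k$ to the intensity of each band of block $k$, for every $k$, and subtract $d_0$ from that of band $j_0$.
\end{lemma}
\begin{proof}
Let $\mathcal M_k$ be the model in which $v_l$ has been added on the blocks $l>k$, and $d_k$ has been subtracted from band $j_k$. Thus $\mathcal M_n$ is the original model. Interpolate linearly from $\mathcal M_k$ to $\mathcal M_{k-1}$.

Along the way, the intensities differ from the original ones by at most $e_T$, and only in bands $i\ge j_{k-1}$. By (L1), the loops of these bands that meet $\bar B_{2^{j_k}}$ have mass at most $C_T$. So if $e_T$ is small, $\Pi(j_{k-1},j_k)$ stays above $P_k/2$.

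As long as the model is tame, \eqref{Pi} and \eqref{size} show that the derivative of $G_b$ is at most
\[
(-d_{k-1}+Cd_k/P_k+C_Tv_k)\,\partial_{j_{k-1}}G_b.
\]
If $C_1$ and $A_T$ are large, this is negative unless the path is constant. So $G_b$ does not increase.
\end{proof}

\subsection{Soups just above the threshold}
Let $U_\alpha$ be the model without grains that has $a_i=\alpha$ for $i\ge0$ and $a_i=\ac/2$ for $i<0$. By scaling, looking at $U_\alpha$ at a larger scale is the same as adding small loops. In particular, $G_j(U_\alpha)$ is nondecreasing in $j$.

\begin{lemma}\label{unif}
Let $\chi>0$ and $\alpha\in[\ac,\frac54\ac]$. If $U_\alpha$ is $2^b$-tame, then $\Pi(i,j)\le C_\chi2^{\chi(j-i)}$ for $0\le i\le j\le b$.
\end{lemma}
\begin{proof}
Choose $T$ so large that $2^{\chi T/2}$ is much larger than $C_1$ and the constants in \eqref{Pi} and \eqref{size}. Put $h_j=8^T2^{-\chi T/2}H_j$.

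After rescaling, $H_j$ concerns a fixed finite Poisson family of loops, whose partition becomes coarser as $j$ grows. The number of changes is at most the number of these loops. Hence $\sum_j|h_{j+1}-h_j|\le C_T$.

Suppose that $h_j\ge\frac12$ at the lower ends of $n$ consecutive blocks. Then $P_k\ge2C_1$ on these blocks. So Lemma \ref{trade} applies with all $v_k$ equal to $e_T/(2A_T)$, and Lemma \ref{tame}(3) gives $n\le C_T$.

Thus any $j$ with $h_j\ge1$ is followed, within $C_T$ blocks, by a value below $\frac12$ or by $b$. The variation of $h$ is bounded, so there are at most $C_T$ such $j$. Multiplying over blocks by \eqref{Pi} proves the lemma.
\end{proof}

A \emph{profile} is a model without grains that has $a_i\in[\ac,\ac+v_*]$ for $i\ge0$ and $a_i=\ac/2$ for $i<0$. We deform a $2^b$-tame profile by
\begin{equation}\label{flow}
a_i(u)=\ac+(1-u)(a_i-\ac)+w(u),\qquad i\ge0,\quad0\le u\le1,
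\end{equation}
where $w(0)=0$ and
\[
w'=\frac{\sum_{i=0}^b(a_i-\ac)\,\partial_iG_b}{\sum_{i=0}^b\partial_iG_b}\in[0,v_*].
\]
This path keeps $G_b$ constant, consists of profiles, and ends at $U_{\ac+w(1)}$.

\begin{lemma}\label{prof}
If $v_*$ is small, every $2^b$-tame profile has $\Pi(i,j)\le C2^{c_0(j-i)/2}$ for $0\le i\le j\le b$.
\end{lemma}
\begin{proof}
By Lemma \ref{unif}, for large $T$ every $2^b$-tame $U_\alpha$ with $\alpha\in[\ac,\frac54\ac]$ has $8^TH_{b-T}\le2^{c_0T/4}$. We prove by induction on $b$ that every $2^b$-tame profile has $8^TH_{b-T}\le2\cdot2^{c_0T/4}$.

A $2^b$-tame profile is $2^{b'}$-tame for $b'\le b-C$. So the induction hypothesis and \eqref{Pi} give $\Pi(i,j)\le C_T2^{c_0(j-i)/2}$ up to $b$, for all $2^b$-tame profiles. By \eqref{star}, $H_{b-T}$ therefore changes by at most $C_Tv_*$ along \eqref{flow}. Taking $8^TC_Tv_*\le1$ closes the induction.
\end{proof}

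The next lemma says that small additions to the critical soup accumulate, however far apart their scales are.

\begin{lemma}\label{acc}
For every small $v>0$ there is $N$ such that the soup with $a_i=\ac+v\mathbf 1_{i\in I}$ percolates whenever $|I|\ge N$.
\end{lemma}
\begin{proof}
Suppose that it does not percolate. Take $T$ large, then $T'$ much larger, and then $v$ small. By discarding indices and rescaling, we may assume that $I=\{i_1<\dots<i_n\}$, with $i_1\ge0$, gaps at least $T'$, and $n\ge N/T'$.

Let $\mathcal M_k$ be the soup with only the first $k$ additions. It is tame at all scales. Put $g_k=G_{i_k+T}(\mathcal M_k)$, and let $Q_k$ be the value of $\Pi(i_k,i_k+T)$ in $\mathcal M_k$. Note that $c_T\le Q_k\le8^T$.

Let $b=i_{k+1}+T$. The addition in band $i_{k+1}$ changes $\Pi(i_{k+1},b)$ by at most $C_Tv$. So by \eqref{size},
\begin{equation}\label{gain}
g_{k+1}\ge G_b(\mathcal M_k)+cvQ_{k+1}.
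\end{equation}

To compare $G_b(\mathcal M_k)$ with $g_k$, lower the intensity to $\ac/2$ in the bands below $-L$. This changes each fixed observable by $o(1)$ as $L\to\infty$. After dilation by $2^L$ the result is a profile, and we run \eqref{flow}, keeping the old numbering of the bands. By Lemma \ref{tame}(3), $w(1)\to0$ as $L\to\infty$. So the velocity $w'$ contributes $o(1)$ to the integral of \eqref{star}.

By \eqref{star} and Lemma \ref{prof}, $H_{i_k}$ changes by at most $C_Tv+o(1)$ along the path. Hence $\Pi(i_k,i_k+T)\le CQ_k$ throughout. A second use of \eqref{star} shows that $G_{i_k+T}$ changes by at most
\[
CvQ_k2^{-c_0T}+Cv2^{-c_0T'/2}+o(1).
\]
At the end of the path $G_b\ge G_{i_k+T}$, and $G_b$ has not moved. Let $L\to\infty$ and use \eqref{gain}. For $T$ and then $T'$ large, we obtain
\[
g_{k+1}-g_k\ge cv(Q_{k+1}-Q_k/2).
\]
Since $0\le g_k\le1$, summing over $k$ bounds $n$ in terms of $v$.
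\end{proof}

\subsection{Decorated soups}

\begin{proposition}\label{marg}
For every $\chi>0$ there are $\alpha_0<\ac$ and $C$ with the following property. Every $2^b$-tame model with all $a_i\in[\alpha_0,\ac]$, and with any decoration, satisfies
\[
\Pi(i,j)\le C2^{\chi(j-i)}\qquad(0\le i\le j\le b).
\]
\end{proposition}
\begin{proof}
Choose $T$ large. By \eqref{Pi}, it suffices to exclude $\prod_{k=1}^nP_k\ge(4C_1)^n$ for $n$ consecutive blocks, when $n$ is large. Suppose that this inequality holds.

Call $k$ a \emph{record} if $\prod_{l<m\le k}P_m\ge(2C_1)^{k-l}$ for all $0\le l<k$. The partial sums of $\log(P_m/(2C_1))$ reach $n\log2$, and their increments are at most $T\log8$. So there are at least $\vartheta n$ records, where $\vartheta=1/(3T)$. This is the argument of Pliss's lemma.

In Lemma \ref{trade}, an addition $v_k$ at a record contributes at most $C_Tv_k2^{l-k}$ to $d_l$. So we can fix a small $v=v(T)$ for which adding $v$ at all records contributes at most $e_T/2$ to every $d_l$. Let $N$ be given by Lemma \ref{acc}.

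Put $W=\lceil4N/\vartheta\rceil$. For large $n$, some window of $W$ blocks contains $N$ records and is at least $\vartheta n/5$ blocks away from both ends. By Lemma \ref{acc}, the critical soup with $v$ added on these $N$ blocks has $G_j>\eps_0$ for some $j$ above the window. Finitely many bands already achieve this, and there are finitely many patterns of records in a window. So $j$ and these bands can be taken within $L$ blocks of the window, where $L$ depends only on $\chi$.

Now add $\ac-\alpha_0$ as well, on all blocks within $L$ of the window. These blocks are within bounded distance of a record. So the contribution to each $d_l$ is at most $C_\chi(\ac-\alpha_0)$, which is less than $e_T/2$ if $\alpha_0$ is close to $\ac$.

By Lemma \ref{trade}, the resulting model is $2^b$-tame. But it has $G_j>\eps_0$, and $2^j\le2^b/K_1$ when $n$ is large. This contradicts Lemma \ref{tame}(1).
\end{proof}

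\begin{proof}[Proof of Theorem \ref{arms}]
The process $\delta_0\cdot\omega_c$ is tame at all scales, and two different crossing clusters imply $\mathsf A$. Apply Proposition \ref{marg}.
\end{proof}

\section{Scaling limit}\label{s:lim}

We now fix $\chi=c_0/100$, the corresponding $\alpha_0$, and $\alpha\in(\alpha_0,\ac)$. Decorations are shrunk by $\delta_0$, and we let the scale of observation $R=\delta_0/\delta$ tend to infinity. By the definition of a decoration, $t_c<\infty$. That $t_c>0$ is shown in Section \ref{s:non}.

\begin{proposition}\label{univ}
The critical models of two decorations $\nu,\nu'$ give values to an observable at scale $2^j$ that differ by at most $C2^{-c_0j/2}$. Here $C$ depends on $L$, on the masses of $\nu,\nu'$ per unit volume, and on their thresholds.
\end{proposition}
\begin{proof}
Consider the models $\alpha\mu+t\nu+t'\nu'$, and let $t_b=\sup\{t:G_b(t,0)\le\eps_0\}$. Define $t_b'$ likewise. By Lemma \ref{tame}(2), $t_b\to t_c(\nu)$ and $t_b'\to t_c(\nu')$ as $b\to\infty$.

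For large $b$, the set $\{(t,t')\in[0,\infty)^2:G_b\le\eps_0\}$ is compact and decreasing. Its boundary in the quadrant is a monotone curve from $(t_b,0)$ to $(0,t_b')$, of length at most $t_b+t_b'$. On this curve $G_b=\eps_0$.

By Lemma \ref{key} and Proposition \ref{marg}, the observable changes along the curve by at most $C(t_b+t_b')2^{(\chi-c_0)j}$. Let $b\to\infty$.
\end{proof}

\begin{proof}[Proof of the scaling limit part of Theorem \ref{main}]
As a reference decoration, take balls with center $x$ and radius $y$ distributed according to
\begin{equation}\label{ball}
\nu^*=\varphi(y)\,y^{-4}\,dx\,dy.
\end{equation}
Here $\sqrt\varphi$ is smooth, nonzero and supported in $[\frac14,\frac12]$, before shrinking. The dilates of $\nu^*$ by factors $\lambda\in[\frac12,1]$ are decorations with the same threshold.

Let $F_R$ be a fixed observable dilated by $R$, evaluated in the critical model of $\nu^*$. By Proposition \ref{univ} and the scale invariance of $\mu$, we have $|F_R-F_{R/\lambda}|\le CR^{-c_0/2}$. So $F_R$ has a limit $F_\infty$, and
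\begin{equation}\label{rate}
|F_R-F_\infty|\le CR^{-c_0/2}.
\end{equation}
By Proposition \ref{univ} again, every decoration gives the same limit. The bounds are uniform over $|f|\le1$, so the convergence holds in total variation.

Next we remove the truncation. In rescaled units, the partitions of the loops in $B_M$ induced by $\omega$ and by $\omega_{\le S}$ agree unless some cluster meeting $B_M$ has diameter at least $S$. By Lemma \ref{tame}(2), this has probability tending to zero as $S\to\infty$, uniformly in $\delta$. So the untruncated partitions converge. Their limits are consistent in $s$ and $M$, and they define $\sim_\alpha$. The same estimate shows that the classes are bounded.

Finally, fix $\eps>0$, and take $M$ large and then $s$ small. By Lemma \ref{tame} and \eqref{expo}, the following holds with high probability, uniformly in small $\delta$. Each cluster that meets $B_{2/\eps}$ lies in $B_M$. Moreover, it either has diameter less than $\eps/3$, or lies within distance $\eps/3$ of its loops of diameter at least $s$.

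For the loops of a cluster, these properties are limits of events involving finitely many loops. So they pass to the classes of $\sim_\alpha$. Matching clusters with classes through their common loops of diameter at least $s$ proves the convergence of clusters.
\end{proof}

\section{Conformal invariance}\label{s:conf}

We work with the critical model of \eqref{ball}. It is invariant under isometries, and its limit is invariant under dilations. It remains to treat the flows $\psi_u$ of the vector fields $2(e\cdot x)x-|x|^2e$, for $e\in\RR^3$. Together with the similarities, these generate the M\"obius group.

The measure $y^{-4}dx\,dy$ on spheres is M\"obius invariant, and the flow changes the radius at rate $2(e\cdot x)y$. Therefore
\begin{equation}\label{gen}
\frac{d}{dh}\Big|_{h=0}(\psi_h)_*(t_c\nu^*)=2(e\cdot x)\,\sigma_x(dy)\,dx,\qquad\sigma_x(dy)=-t_c\varphi'(y)y^{-3}dy.
\end{equation}
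The signed direction $\sigma=\sigma_x(dy)\,dx$ is the derivative of the decoration under dilations. Write $D_{\sigma_x}f=\int D_{\bar B(x,y)}f\,\sigma_x(dy)$.

\begin{lemma}\label{neutral}
If $|f|\le1$ and $f$ is outer at $\rho$ around $x$, then $|D_{\sigma_x}f|\le C\rho^{-3-c_0/4}$.
\end{lemma}
\begin{proof}
If $\Pi(0,j)\le2^{-c_0j/4}$ for all large $j$, this follows from \eqref{triv}. Otherwise there are arbitrarily large $j$ with $\Pi(0,j)>2^{-c_0j/4}$.

By scaling, $\partial_\sigma G_R=-R\,\frac{d}{dR}G_R$. So by \eqref{rate} and the mean value theorem, there is $R\in[2^j,2^{j+1}]$ with $|\partial_\sigma G_R|\le C2^{-c_0j/2}$. The proof of \eqref{size} applies to this $R$ and gives $\partial_0G_R\ge c\Pi(0,j)$.

Apply Proposition \ref{det} to $f$ and to the translates of the function defining $G_R$. Integrate over these translates, over $\zeta$ with respect to $\sigma_x$, and over the loops $\zeta'$ of band $0$ with circumcenter $x$. Together with \eqref{triv}, this gives
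\[
|D_{\sigma_x}f|\,\partial_0G_R\le C\pi(1,\rho)\big(|\partial_\sigma G_R|+\rho^{-c_0}\Pi(0,j)\big).
\]
Divide by $\partial_0G_R$, let $j\to\infty$, and use $\pi(1,\rho)\le C\rho^{-3+\chi}$.
\end{proof}

\begin{proof}[Proof of the conformal invariance part of Theorem \ref{main}]
The points $\psi_u(\infty)$, $0<u\le1$, form a ray, which the loops almost surely avoid. So it suffices to consider a function $\Phi$, with $|\Phi|\le1$, of the loops of diameter at least $s$ in a compact set disjoint from this ray, and of their partition.

Dilate the whole picture by $R$, so that now $|e|\le C/R$. For $0\le u\le1$, the function $f=\Phi\circ\psi_u$ involves only loops in $B_{CR}$ of diameter at least $R/C$. By convergence in total variation, it suffices to show that $|\frac d{du}\EE[\Phi(\psi_u\omega)]|\le CR^{-c}$.

\textbf{Step 1: The derivative.} By (L1), applying $\psi_h$ changes only the law of the grains. We claim that
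\begin{equation}\label{ward}
\frac{d}{dh}\Big|_{h=0}\EE f(\psi_h\omega)=\lim_{M\to\infty}\int_{B_M}2(e\cdot x)\,D_{\sigma_x}f\,dx.
\end{equation}
Fix $R$, and change the law of the grains in dyadic shells, from the outside in. For a shell of radius $\rho\le|h|^{-2/5}$, the squared Hellinger distance between the two laws is at most $Ch^2\rho^5$, because $\sqrt\varphi$ is smooth. So their total variation distance is at most $C|h|\rho^{5/2}$. We treat everything beyond $|h|^{-2/5}$ as one shell, for which this bound is trivial.

A change in such a shell affects $f$ only if $\mathsf A(CR,\rho/2)$ occurs. This event is independent of the grains of the shell, and has probability at most $C_R\rho^{-3+\chi}$. Hence the shells beyond $M$ contribute at most $C_R|h|M^{-1/2+\chi}$. Inside $B_M$, use Russo's formula and \eqref{gen}. This proves \eqref{ward}.

\textbf{Step 2: The estimate.} Put $\rho=|x|\vee R$. The function $f$ is outer at $c\rho$ around $x$, so Lemma \ref{neutral} applies.

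When $|x|\ge C'R$ there is a second bound. A grain at $x$ affects $f$ only if $\mathsf A(1,\rho/4)$ occurs around $x$ and $\mathsf A(CR,\rho/2)$ occurs around the origin. By Proposition \ref{qm}(3), this has probability at most $C\rho^{-3+\chi}(R/\rho)^{1.4}$. Summing over dyadic $\rho\ge R$, we bound \eqref{ward} by
\[
C\sum_\rho\frac\rho R\,\min\big\{\rho^{-c_0/4},\ \rho^{\chi}(R/\rho)^{1.4}\big\}.
\]
Split the sum at $\rho=R^{1+c_0/8}$. Since $\chi=c_0/100$, both parts are at most $CR^{-c}$.
\end{proof}

\section{Non-triviality of the gluing}\label{s:non}

\begin{proof}[Proof of the non-triviality part of Theorem \ref{main}]
Fix a decoration $\nu$ and $j\ge1$. Let $G_{j-1}(t)$ refer to the model $\alpha\mu+t\nu$, and put
\[
g(t)=G_{j-1}(t)-G_{j-1}(0)+t\,2^{-c_0j/2}.
\]
Consider the path of models with decoration $t\nu$, with $a_i=\alpha$ for $i\ne j$, and with $a_j=\ac-C_2g(t)$. We follow it as long as $a_j\ge\alpha$. Note that $G_{j-1}$ does not depend on $a_j$.

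Suppose that a model on this path is $2^b$-tame, with $b\ge j$. Apply \eqref{det2} to the directions $\nu,\mu_0$ and the observables $G_b,G_{j-1}$. With \eqref{size} and Proposition \ref{marg}, we get
\[
\partial_\nu G_b\le\frac{\partial_0G_b}{\partial_0G_{j-1}}\,\partial_\nu G_{j-1}+C\Pi(0,b)2^{-c_0j}\le Cg'(t)\,\partial_jG_b.
\]
So $G_b$ does not increase along the path if $C_2=C_2(\nu)$ is large.

At $t=0$ the model is dominated by $\mathcal L_{\ac}$. Hence it is tame at all scales along the whole path. It dominates $\alpha\mu+t\nu$, so the path cannot continue past $t_c$. Since $g$ is continuous on a neighborhood of $[0,t_c]$, we conclude that
\[
g(t_c)\ge(\ac-\alpha)/C_2\qquad\text{for every }j.
\]

In particular, $t_c>0$. Moreover, for all large $j$, the critical value of $G_{j-1}$ exceeds its value for the soup alone by a fixed positive amount. Put $R=2^{j-1}$. With probability bounded below, two loops in $B_{50K_0R}$ of diameter at least $R/K_0^2$ are then connected in $\omega_{\le R}$, but not by the loops of $\omega_{\le R}$.

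By \eqref{expo}, we may also require that their cluster stays in $B_{MR}$, for a large fixed $M$. Independently, with probability bounded below, no loop larger than $R$ meets $B_{MR}$. The two loops then lie in the same critical cluster but in different clusters of the soup.

This event is determined by the soup and the critical partition. The soup has the same law for every $\delta$. So, up to an arbitrarily small probability, its partition of these loops is a function of finitely many loops. Convergence in total variation therefore carries the event to $(\mathcal L_\alpha,\sim_\alpha)$.
\end{proof}

\end{document}
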